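\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\Hcal{{\mathcal H}}
\def\Xcal{{\mathcal X}}
\def\Ccal{{\mathcal C}}
\def\Pcal{{\mathcal P}}
\def\Ocal{{\mathcal O}}
\def\Lcal{{\mathcal L}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\bt{{\mathbf t}}
\def\bs{{\mathbf s}}
\def\bw{{\mathbf w}}
\def\br{{\mathbf r}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}

\title[First homology and Picard groups of Hurwitz spaces]
{First homology and Picard groups\\ of Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the group of liftable braids of a connected simple cover of the
disc of degree at least $5$ and genus at least $3$ has abelianization
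$\Z\oplus\Z/12$, whatever the monodromy along the boundary. For the Hurwitz
space of simply branched covers of the line of any degree $d\ge4$ and any genus
$g\ge3$, we prove that the first integral homology group is $\Z/M\oplus\Z/12$,
where $M=(b-1)\gcd(b,4)$ and $b=2g+2d-2$. As an application, using Wen's proof
of the Picard rank conjecture, we determine the integral Picard groups of all
these Hurwitz spaces, with explicit generators. These groups were previously
computed for $d\le5$.
\end{abstract}
\maketitle

The integral Picard groups of Hurwitz spaces have been computed in those degrees
$d$ in which covers can be described by explicit equations: by Arsie and Vistoli
\cite{AV} for $d=2$, by Bolognesi and Vistoli \cite{BV} for $d=3$, and by Canning
and Larson \cite{CL} for $d=4,5$. More is known with rational coefficients. The
Picard rank conjecture says that every line bundle on the space of simply
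branched covers of degree $d$ and genus $g$ is torsion. It was proved for
$d\le5$ in \cite{DP}, for $d\ge g$ in \cite{M}, for $g$ large with respect to
$d$ in \cite{LL}, and in general in a recent preprint of Wen \cite{W}. In their
range of large $g$, Landesman and Levy \cite{LL} also describe the torsion of
order prime to $d!$. Here we find all the torsion, for every $d\ge4$ and every
$g\ge3$. We bound it from below by divisibility properties of the divisors of
degenerate covers, and from above by relations between liftable braids. The
second step is in the spirit of Harer's use of the lantern relation \cite{H}.

We work over $\mathbb C$. Let $\Hcal_{d,g}$ be the stack of degree $d$ maps
$f:C\to P$, where $C$ and $P$ are smooth connected projective curves of genera
$g$ and $0$; isomorphisms act on both curves. Let
$\Hcal^s_{d,g}\subset\Hcal_{d,g}$ be the open substack of covers with
$b=2g+2d-2$ distinct branch points. Fundamental groups and homology are those of
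the stacks. Unless stated otherwise, $d\ge4$ and $g\ge3$. Put
\[
\epsilon=\begin{cases}1,& b\equiv0\pmod4,\\ 2,& b\equiv2\pmod 4,\end{cases}
\qquad M=\frac{4(b-1)}{\epsilon}=(b-1)\gcd(b,4).
\]

We also need the stack $\Xcal$ of finite degree $d$ maps $f:C\to P$, with $P$ as
before, where $C$ is a connected, at worst nodal curve of arithmetic genus $g$
and the branch divisor contains at least $b-1$ distinct points. It is smooth and
contains $\Hcal^s_{d,g}$ as a dense open substack. Write
$\Ccal\xrightarrow{f}\Pcal\xrightarrow{q}\Xcal$ for the universal cover, and put
$\pi=q\circ f$. The following classes in $\Pic(\Xcal)$ will be used:
\begin{itemize}
\item the Hodge class $\lambda=\det\pi_*\omega_\pi$;
\item the class $\eta$ defined by
$q^*\eta=(\det f_*\Ocal_\Ccal)^{-\epsilon}\otimes\omega_q^{\epsilon b/4}$
(the right-hand side has degree $0$ on the fibers of $q$);
\item the divisor $D_1$ of covers with nodal source, irreducible or not;
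\item the divisor $D_2$ of covers with two simple ramification points in one
fiber;
\item the divisor $D_3$ of covers with a point of ramification index $3$.
\end{itemize}
The three divisors are disjoint, and their complement is $\Hcal^s_{d,g}$. The
stack $\Xcal\setminus D_1$ is open in the smooth stack $\Hcal_{d,g}$, with
complement of codimension at least $2$. These two stacks therefore have the same
fundamental group and the same Picard group.

Our goal is to prove that $\lambda$ and $\eta$ form a basis of
$\Pic(\Hcal_{d,g})$ and that
\[
\Pic(\Hcal^s_{d,g})\cong H_1(\Hcal^s_{d,g},\Z)\cong\Z/M\oplus\Z/12,
\]
see Theorem \ref{main}. Thus the answer depends on $d$ and $g$ only through the
number of branch points.

Let us recall how simple covers of a disc are encoded. A {\em system} of degree
$d$ and length $n$ is a sequence $\bt=(t_1,\dots,t_n)$ of transpositions in
$S_d$. Its {\em product} $t_1\cdots t_n$ is the monodromy along the boundary of
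the disc. The {\em orbits} of $\bt$ are those of the group generated by its
entries; this group is the product of the symmetric groups of the orbits. A
system with one orbit is {\em connected}, and its {\em genus} $g$ is given by
\begin{equation}\label{RH}
n=2g-2+d+\ell,
\end{equation}
where $\ell$ is the number of cycles of the product. The same formula assigns a
genus to each orbit of an arbitrary system. The braid group $B_n$ acts on systems
on the right: the generator $\sigma_i$ replaces $(t_i,t_{i+1})$ with
$(t_{i+1},\,t_{i+1}t_it_{i+1})$. The stabilizer $L(\bt)\subset B_n$ is the group
of {\em liftable braids}. We rely on three known results.

\begin{enumerate}[label=(\Alph*)]
\item (Clebsch, L\"uroth, Kluitmann \cite{K}.) Connected systems with the same
degree, length and product form a single orbit of the braid group.

\item (Mulazzani and Piergallini \cite{MP}; see also \cite{WW}.) The group
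$L(\bt)$ is generated by the powers of half twists that it contains, that is, by
its elements of the form $\beta\sigma_1^j\beta^{-1}$ with $\beta\in B_n$,
$j\in\Z$.

\item (Wen \cite[Theorem 1.1]{W}.) $\Pic(\Hcal^s_{d,g})\otimes\Q=0$ for all
$d\ge2$ and $g\ge0$.
\end{enumerate}
Statement (C) is used only in the last part of Theorem \ref{main}.

Two equal consecutive entries $(u,u)$ will be called a {\em pair} and denoted by
$\hat u$. The following standard observations will be used repeatedly.

\begin{enumerate}[label=(P\arabic*)]
\item A pair can be carried as a unit past a neighboring entry $y$ in two ways:
\[
(y,u,u)\,\sigma_1\sigma_2=(u,u,y),\qquad
(u,u,y)\,\sigma_2\sigma_1=(y,yuy,yuy).
\]
Hence a pair can be moved to any position, and conjugated by any element of the
group generated by the other entries, without changing those entries.

\item In every degree at least $2$ there are connected systems with any
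prescribed product and genus: factor each cycle in the shortest way, and add
pairs. Combining this with (A), we obtain the following. If an orbit $\Omega$ of
a system $\bw$ has genus at least $j\ge1$, and $u$ is any transposition of two
elements of $\Omega$, then $\bw$ is braid equivalent to a system
$(\hat u,\dots,\hat u,\br)$ with $j$ pairs, where $\br$ has the same orbits as
$\bw$.
\end{enumerate}

The stack $\Hcal^s_{d,g}$ is a finite unramified cover of the stack of genus $0$
curves with $b$ unordered marked points. Its fundamental group is the subgroup of
the mapping class group $\Mod_{0,b}$ of the sphere that preserves the monodromy
of a given cover up to conjugation in $S_d$.

\begin{lemma}\label{onto}
Let $\bt$ be a connected system of degree $d$, genus $g$ and product $1$. The
natural map $B_b\to\Mod_{0,b}$ sends $L(\bt)$ onto $\pi_1(\Hcal^s_{d,g})$.
\end{lemma}
\begin{proof}
The map $B_b\to\Mod_{0,b}$ is surjective. If $\beta$ represents an element of
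$\pi_1(\Hcal^s_{d,g})$, then $\bt\beta$ is obtained from $\bt$ by a simultaneous
conjugation. The braid
$\theta=\sigma_1\cdots\sigma_{b-2}\sigma_{b-1}^2\sigma_{b-2}\cdots\sigma_1$ is
trivial in $\Mod_{0,b}$, and it conjugates any system with product $1$ by its
first entry. The braid action commutes with simultaneous conjugation, and by
(P2) any transposition can be made the first entry. So the conjugates of $\theta$
realize conjugation by every transposition. Multiplying $\beta$ by suitable
conjugates of $\theta$, we get an element of $L(\bt)$ with the same image.
\end{proof}

The geometric input is a divisibility statement in the integral Picard group.

\begin{proposition}\label{div}
The following relations, all of whose coefficients are integers, hold in
$\Pic(\Xcal)$:
\begin{align}
D_1+2D_2+3D_3&=M\eta,\label{relM}\\
D_3&=3\Big(8\lambda+\frac4\epsilon\,\eta-D_1\Big),\label{rel3}\\
D_2&=4\Big(\frac{b-10}{2\epsilon}\,\eta-9\lambda+D_1\Big).\label{rel4}
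\end{align}
\end{proposition}

Over $\Q$ these relations go back to the formula for the Hodge class that
Kokotov, Korotkin and Zograf \cite{KKZ} derived from the divisor of the tau
function; see \cite{GK} for an algebraic proof. We prove the integral version in
Appendix \ref{app}.

We turn to the upper bound. Fix a connected system $\bt$ of degree $d\ge4$, genus
$g\ge3$ and length $n$. Its product is arbitrary, subject to one condition:
\begin{equation}\label{hyp}
\text{if $d=4$, the product of $\bt$ has a fixed point.}
\end{equation}
Let $A$ be the abelianization of $L(\bt)$, written additively. By (A), the braid
orbit $O$ of $\bt$ consists of all connected systems with the same degree, length
and product.

\begin{definition}
For $\bs=\bt\beta\in O$ and $\gamma\in L(\bs)$, let $[\gamma]_\bs\in A$ be the
class of $\beta\gamma\beta^{-1}$. The {\em type} of $\bs$ is the order
$k\in\{1,2,3\}$ of the permutation $s_1s_2$, and
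$e(\bs)=[\sigma_1^k]_\bs$.
\end{definition}

The class $[\gamma]_\bs$ does not depend on the choice of $\beta$, and
\begin{equation}\label{conj}
[\gamma]_\bs=[\beta^{-1}\gamma\beta]_{\bs\beta}\quad\text{for all }\beta\in B_n.
\end{equation}
The braid $\sigma_1^j$ fixes $\bs$ if and only if the type of $\bs$ divides $j$.
So by (B) the elements $e(\bs)$, $\bs\in O$, generate $A$. A braid that moves the
first two strands as a unit and returns them to the front commutes with
$\sigma_1$; by \eqref{conj}, applying it to $\bs$ does not change $e(\bs)$.

\medskip
\textbf{Classes of half twists.} Most of the generators coincide.

\begin{lemma}\label{types}
For $k=2,3$ the class $e(\bs)$ takes the same value $e_k$ on all $\bs\in O$ of
type $k$. It also takes the same value $e_1$ on all $\bs=(\hat u,\bw)\in O$ with
$\bw$ connected.
\end{lemma}
\begin{proof}
The last assertion follows from (P1) and (A).

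Let $\bs=(s_1,s_2,\bw)$ have type $2$ or $3$, and put $c=s_1s_2$. The
factorizations of $c$ into two transpositions form one orbit of $\sigma_1$. So we
treat the first two strands as a single entry $c$, and it suffices to show that
all sequences $(c,\bw)$ arising from systems of the given type are braid
equivalent.

First we check that the group $G$ generated by $c$ and $\bw$ is $S_d$. It is
transitive, because $\langle c\rangle$ and $\langle s_1,s_2\rangle$ have the same
orbits. The transpositions contained in $G$ generate a nontrivial normal subgroup
$N$, whose orbits have equal size, at least $2$. The entries of $\bw$ preserve
these orbits, so $c$ permutes them transitively. Suppose that there are several
of them. Then $c$ has no fixed points, so $d=4$ and $N$ has two orbits. The
product of $\bs$ interchanges these two orbits, contrary to \eqref{hyp}. Hence
$N$ is transitive and $G=N=S_d$.

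Let $\bw$ have $m$ orbits, of total genus $g'$. Its product has at most $\ell+2$
cycles, where $\ell$ is the number of cycles of the product of $\bt$. By
\eqref{RH},
\[
2g-4+d+\ell=n-2\le 2g'-2m+d+\ell+2,
\]
so that $g'\ge g-3+m\ge1$. By (P2) we may assume that $\bw=(\hat v,\bw')$, where
$\bw'$ has the same orbits as $\bw$. Then $c$ and $\bw'$ generate $S_d$, and by
(P1) we can replace $v$ with any transposition. If $m>1$, we choose $v$ joining
two orbits, which decreases $m$.

Repeating this, we reach a sequence $(c,\hat v,\bw')$ with $\bw'$ connected and
$v$ arbitrary. Two elementary moves turn $(c,v)$ into $(v,vcv)$ and then into
$(vcv,v')$ for some transposition $v'$. The entries following $vcv$ still form a
connected system, so the procedure can be iterated. Thus $c$ can be replaced with
any of its conjugates, with $\bw$ connected. Once $c$ is fixed, (A) applied to
$\bw$ finishes the proof.
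\end{proof}

By \eqref{conj}, $[\sigma_i^k]_\bs=e_k$ whenever $s_is_{i+1}$ has order $k=2$ or
$3$.

\medskip
\textbf{Twists around pairs.} The braid $\rho=\sigma_2\sigma_1\sigma_3\sigma_2$
takes $(\hat u,\hat v,\br)$ to $(\hat v,\hat u,\br)$. For
$\bs=(\hat u,\hat v,\br)\in O$ we may therefore put $p(\bs)=[\rho^2]_\bs$.

\begin{lemma}\label{pairs}
If $u=v$, then $p(\bs)=8e_1$. If $u$ and $v$ are disjoint, then $p(\bs)=4e_2$. In
the remaining case, with $w=uvu$,
\begin{equation}\label{overlap}
p(\hat u,\hat v,\br)=3e_3+e(\hat v,\hat w,\br)
-e(\hat u,\hat v,\br)-e(\hat v,\hat u,\br).
\end{equation}
\end{lemma}
\begin{proof}
If $u=v$, the whole group $B_4$ fixes $\bs$. Its generators are conjugate to
$\sigma_1$, whose class is $e_1$ since $(\hat u,\br)$ is connected. The word
$\rho^2$ has eight letters.

If $u$ and $v$ are disjoint, $B_4$ merely permutes the first four entries, so the
pure braid group on four strands fixes $\bs$. In its abelianization, $\rho^2$ is
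the sum of the four standard generators that link one of the strands $1,2$ with
one of the strands $3,4$. Each of them has class $e_2$.

In the last case put $x=\sigma_1\sigma_3$ and $y=\sigma_2$. The braid $\rho=yxy$
commutes with $x$, so $\rho x=yxyx=xyxy$ commutes with both $x$ and $y$.
Therefore
\begin{equation}\label{word}
y^3\cdot(y^{-1}x)\,y\,(y^{-1}x)^{-1}\cdot y^{-1}x^3y
=y\,(yxyx)\,xy=x\rho^2 .
\end{equation}
We have
\[
\bs\,y^{-1}=(u,w,u,v,\br),\qquad \bs\,y^{-1}x=(w,v,v,w,\br).
\]
So each of the three factors on the left of \eqref{word} fixes $\bs$. By
\eqref{conj} and (P1), their classes are $e_3$, $e(\hat v,\hat w,\br)$ and
$2e_3$, while $[x]_\bs=e(\hat u,\hat v,\br)+e(\hat v,\hat u,\br)$. This gives
\eqref{overlap}.
\end{proof}

Let $Z_m=(\sigma_1\cdots\sigma_{m-1})^m$ be the full twist on the first $m$
strands; it is central in $B_m$. Consider a system
$\bs=(\hat u_1,\dots,\hat u_j,\br)\in O$. Doubling of strands is a homomorphism
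$B_j\to B_{2j}$ that sends $\sigma_1$ to $\rho$, and its image acts on $\bs$ by
permuting the pairs. The braid $Z_{2j}$ is the product of the double of $Z_j$ and
of $\sigma_1^2\sigma_3^2\cdots\sigma_{2j-1}^2$. In the abelianization of the pure
braid group on $j$ strands, $Z_j$ is the sum of all $\binom j2$ standard
generators. Hence
\begin{equation}\label{twist}
[Z_{2j}]_\bs=2\sum_{i=1}^j e(\bs^{i})+\sum_{1\le i<l\le j}p(\bs^{il}).
\end{equation}
Here $\bs^i$ is obtained from $\bs$ by any permutation of the pairs that puts the
$i$-th pair first, and $\bs^{il}$ by any permutation that puts the $i$-th and
$l$-th pairs in the first two places.

Both relations that we need come from evaluating $Z_6$ by \eqref{twist} on two
systems in the same orbit of $B_6$.

\medskip
\textbf{A relation on three sheets.} This relation also accounts for the
generators $e(\hat v,\bw)$ with $\bw$ disconnected, which Lemma \ref{types} left
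out.

\begin{lemma}\label{three}
We have $3e_3=9e_1$, and $e(\bs)=e_1$ for every $\bs\in O$ of type $1$.
\end{lemma}
\begin{proof}
Let $\bs=(\hat v,\bw)$ and $e'=e(\bs)$. By \eqref{RH}, either $\bw$ is connected
of genus $g-1\ge2$, or it has two orbits, joined by $v$, whose genera add up to
$g\ge3$. In both cases we can write $v=(j\,l)$, where $j$ lies in an orbit
$\Omega$ of $\bw$ of genus at least $2$, and we can choose
$i\in\Omega\setminus\{j,l\}$. Put $u=(i\,j)$ and $w=(i\,l)$. By (P2) we may
assume that $\bw=(\hat u,\hat u,\br)$, where $\br$ has the same orbits as $\bw$.
Thus $e'=e(\hat v,\hat u,\hat u,\br)$. The systems $(\hat v,\br)$ and
$(\hat w,\br)$ are connected, so by Lemma \ref{types} every other value of $e$
occurring below is $e_1$.

For the system $(\hat u,\hat u,\hat v,\br)$ the three terms $e$ in \eqref{twist}
are $e_1,e_1,e'$. By Lemma \ref{pairs}, one of the terms $p$ is $8e_1$, and each
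of the other two is
\[
p(\hat u,\hat v,\hat u,\br)=3e_3+e_1-e_1-e'.
\]
Hence $[Z_6]=12e_1+6e_3$.

For the system $(\hat u,\hat w,\hat v,\br)$ all three terms $e$ equal $e_1$, and
\[
p(\hat u,\hat w,\hat v,\br)=p(\hat u,\hat v,\hat w,\br)=3e_3-e_1,\qquad
p(\hat w,\hat v,\hat u,\br)=3e_3+e'-2e_1,
\]
where the last equality uses $wvw=u$. Hence $[Z_6]=2e_1+9e_3+e'$.

The second system is obtained from the first by conjugating its second pair by
$v$. By (P1) this is done by a braid in $B_6$, which commutes with $Z_6$. So the
two values agree, and
\[
e'=10e_1-3e_3 .
\]
The right-hand side does not depend on $\bs$, and the left-hand side equals $e_1$
when $\bw$ is connected. Both assertions follow.
\end{proof}

\textbf{A relation on four sheets.} Lemmas \ref{pairs} and \ref{three} show that
$p(\hat u,\hat v,\br)=8e_1$ unless $u$ and $v$ are disjoint. The next lemma
removes this exception.

\begin{lemma}\label{four}
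We have $4e_2=8e_1$. Consequently, if $\bs\in O$ begins with $j$ pairs, then
\begin{equation}\label{full}
[Z_{2j}]_\bs=2j(2j-1)\,e_1 .
\end{equation}
\end{lemma}
\begin{proof}
Take a connected system $\br$ of genus $g-3$ with the same product as $\bt$. Put
in front of it either the three pairs made of the transpositions
$(12),(13),(14)$, or the three pairs made of $(12),(23),(34)$. Both systems
belong to $O$. By (A), applied in degree $4$, they lie in one orbit of $B_6$.
Formula \eqref{twist} gives $[Z_6]=6e_1+24e_1$ for the first and
$[Z_6]=6e_1+16e_1+4e_2$ for the second, so $4e_2=8e_1$. Now every term $p$ in
\eqref{twist} equals $8e_1$, and $2j+8\binom j2=2j(2j-1)$.
\end{proof}

The upper bound given by these lemmas matches the lower bound given by
Proposition \ref{div}.

\begin{theorem}\label{main}
Let $d\ge4$, $g\ge3$, $b=2g+2d-2$ and $M=(b-1)\gcd(b,4)$.
\begin{enumerate}[label=\rm(\roman*)]
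\item For every connected system $\bt$ of degree $d$ and genus $g$ satisfying
\eqref{hyp}, the abelianization of the group of liftable braids $L(\bt)$ is
\[
\langle e_1,e_2,e_3\mid 3e_3=9e_1,\ 4e_2=8e_1\rangle\cong\Z\oplus\Z/12 .
\]
\item $H_1(\Hcal^s_{d,g},\Z)\cong\Z/M\oplus\Z/12$ and $H_1(\Hcal_{d,g},\Z)=0$.
\item The torsion subgroup of $\Pic(\Hcal^s_{d,g})$ is generated by $\lambda$ and
$\eta$ and is isomorphic to $\Z/M\oplus\Z/12$.
\item The integral Picard groups are
\[
\Pic(\Hcal^s_{d,g})\cong\Z/M\oplus\Z/12,\qquad
\Pic(\Hcal_{d,g})=\Z\lambda\oplus\Z\eta .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We first construct three characters. Suppose that the product of $\bt$ is $1$.
Under the map of Lemma \ref{onto}, the class $e_k$ goes to the class of a small
loop around $D_k$; see Appendix \ref{app}. If $\Lcal$ is a line bundle on $\Xcal$
with $\Lcal^{m}\cong\Ocal(\sum a_kD_k)$, the $m$-th roots of the canonical section
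form a $\mu_m$-torsor over $\Hcal^s_{d,g}$. Its monodromy is a homomorphism
$H_1(\Hcal^s_{d,g},\Z)\to\Z/m$ that takes $e_k$ to $a_k$. Applying this to
\eqref{relM}, \eqref{rel3} and \eqref{rel4}, we get characters
$\chi_M,\chi_3,\chi_4$ with values in $\Z/M$, $\Z/3$, $\Z/4$:
\begin{equation}\label{table}
\begin{array}{c|ccc}
 & e_1 & e_3-3e_1 & e_2-2e_1\\ \hline
\chi_M&1&0&0\\
\chi_3&0&1&0\\
\chi_4&0&0&1
\end{array}
\end{equation}

(i) By (B) and Lemmas \ref{types}, \ref{three} and \ref{four}, the elements $e_1$,
$e_3-3e_1$ and $e_2-2e_1$ define a surjection
$\Z\oplus\Z/3\oplus\Z/4\to A$. Append $d-\ell$ transpositions to $\bt$ to get a
connected system $\bt'$ of genus $g$ with product $1$. The inclusion
$L(\bt)\subset L(\bt')$ preserves types, so it takes $e_k$ to $e_k$. Thus $\chi_3$
and $\chi_4$ pull back to $A$, with the values \eqref{table}. The exponent sum of
a braid is a homomorphism $A\to\Z$ that takes $e_k$ to $k$. These three
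homomorphisms together form a left inverse of our surjection, which is therefore
an isomorphism.

(ii) Choose $\bt$ consisting of $b/2$ pairs. By Lemma \ref{onto},
$H_1(\Hcal^s_{d,g},\Z)$ is a quotient of $A$. In $\Mod_{0,b}$ we have $Z_b=1$. We
also have $Z_{b-2}=\sigma_{b-1}^2$, since on the sphere these are Dehn twists
about the same curve. By \eqref{full} and Lemma \ref{three}, these equalities give
\[
b(b-1)\,e_1=0,\qquad \big((b-2)(b-3)-2\big)e_1=(b-4)(b-1)\,e_1=0 .
\]
Hence $Me_1=0$, and $\Z/M\oplus\Z/3\oplus\Z/4$ surjects onto
$H_1(\Hcal^s_{d,g},\Z)$. By \eqref{table} this surjection has a left inverse. The
group $H_1(\Hcal_{d,g},\Z)$ is a further quotient, in which $e_2=e_3=0$. It
vanishes because $e_1=3e_3-4e_2$.

(iii) A nonconstant invertible regular function on $\Hcal^s_{d,g}$ would give a
nonzero class in $H^1(\Hcal^s_{d,g},\Z)$. By (ii) there is no such function. The
Kummer sequence then identifies the torsion subgroup of $\Pic(\Hcal^s_{d,g})$
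with the group of characters of $H_1(\Hcal^s_{d,g},\Z)$, a torsor corresponding
to its associated line bundle. This group is generated by $\chi_M,\chi_3,\chi_4$,
whose line bundles are integral combinations of $\lambda$ and $\eta$. Conversely,
$\lambda$ and $\eta$ are torsion on $\Hcal^s_{d,g}$ by \eqref{relM} and
\eqref{rel3}.

(iv) The first assertion follows from (iii) and (C). The divisors $D_2$ and $D_3$
are irreducible: this is the transitivity of the braid action on the sequences
$(c,\bw)$ shown in the proof of Lemma \ref{types}. As invertible functions on
$\Hcal^s_{d,g}$ are constant, we have an exact sequence
\[
0\longrightarrow\Z D_2\oplus\Z D_3\longrightarrow\Pic(\Hcal_{d,g})
\longrightarrow\Pic(\Hcal^s_{d,g})\longrightarrow0 .
\]
So $\Pic(\Hcal_{d,g})$ has rank $2$ and is generated by $\lambda,\eta,D_2,D_3$.
By \eqref{rel3} and \eqref{rel4}, restricted to $\Xcal\setminus D_1$, the last
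two generators are redundant. An abelian group of rank $2$ with two generators is
free on them.
\end{proof}

\begin{remark}
The bound $g\ge3$ cannot be lowered. Relations \eqref{relM}--\eqref{rel4} hold
over $\Q$ in genus $2$ as well, and there $\lambda$ is torsion. So $D_2$ and $D_3$
are linearly dependent in $\Pic(\Hcal_{d,2})$, the stack $\Hcal^s_{d,2}$ carries a
nonconstant invertible function, and its first homology is infinite. Part (i)
makes no claim about the two cycle types $(4)$ and $(2,2)$ in degree $4$ that
\eqref{hyp} excludes.
\end{remark}

Here are two independent checks of the formulas.

\smallskip
\emph{Example 1.} For $d=4$ we have $M=8g+20$ if $g$ is odd and $M=4g+10$ if $g$
is even. For $d=5$ we have $M=4g+14$ if $g$ is odd and $M=8g+28$ if $g$ is even.
The resulting groups $\Z/M\oplus\Z/12$ are those found for $g\ge3$ in
\cite[Corollary 1.3]{CL} from the structure theory of covers of degrees $4$
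and $5$. In the first new degree, $d=6$, we get
\[
\Pic(\Hcal^s_{6,g})\cong
\begin{cases}
\Z/(8g+36)\oplus\Z/12,& g\ge3\text{ odd},\\
\Z/(4g+18)\oplus\Z/12,& g\ge4\text{ even}.
\end{cases}
\]

\smallskip
\emph{Example 2.} Project a general quartic surface in $\mathbb P^3$ to the plane
from a general point, and take a general pencil of lines. This gives a map
$\mathbb P^1\to\Xcal$ with $d=4$, $g=3$, $b=12$, $\epsilon=1$ and $M=44$. The
branch curve has class $36$, $12$ nodes and $24$ cusps, and these numbers are the
degrees of $D_1,D_2,D_3$. The degree of $\lambda$ is $4$. Relation \eqref{relM}
reads $132=44\deg\eta$, so $\deg\eta=3$. Then \eqref{rel3} and \eqref{rel4} become
$24=3(32+12-36)$ and $12=4(3-36+36)$.

\begin{remark}
On $\Hcal^s_{d,g}$ relations \eqref{rel3} and \eqref{rel4} take the form
$24\lambda+\frac{12}\epsilon\eta=0$ and $\frac{2b-20}\epsilon\eta-36\lambda=0$.
Their determinant is $12M$, so by part (iii) there are no other relations between
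$\lambda$ and $\eta$. Since $\gcd(12,2b-20)=4\gcd(3,b-1)$, the Hodge class on
$\Hcal^s_{d,g}$ has order exactly $12(b-1)/\gcd(3,b-1)$.
\end{remark}

\appendix
\section{Divisor classes of degenerate covers}\label{app}

This appendix contains the proof of Proposition \ref{div}. The multiplicity of a
point $x\in P$ in the branch divisor is the total ramification of the
normalization of $C$ over $x$, plus twice the number of nodes over $x$. So a
double branch point arises in exactly three ways, which correspond to $D_1$, $D_2$
and $D_3$. Deformations of $f$ with fixed target are products of deformations of
its germs at the points where it is not \'etale. Over the double branch point, in
a local coordinate $x$ on $P$, the versal families are
\[
\begin{array}{ll}
D_1:& z^2=(x-c)^2-a,\\[2pt]
D_2:& x=z_1^2+c,\quad x=z_2^2+c+a,\\[2pt]
D_3:& x=z^3+az+c.
\end{array}
\]
The parameters $a,c$ and the other $b-2$ branch points are coordinates on the
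deformation space, and $D_k=\{a=0\}$. In the $k$-th family, the squared difference
of the two nearby branch points is a nonzero constant times $a^k$. Thus a small
loop around $D_k$ is the $k$-th power of a half twist of these two points.
Conversely, let $\bs$ be a connected system of type $k$ with product $1$. Over a
disc containing its first two branch points, the corresponding cover is the $k$-th
model together with unramified sheets. So $\sigma_1^k\in L(\bs)$ represents a
small loop around $D_k$.

\begin{lemma}\label{free}
The group $\Pic(\Xcal)$ has no torsion.
\end{lemma}
\begin{proof}
The map $\pi_1(\Hcal^s_{d,g})\to\pi_1(\Xcal)$ is surjective. By Lemma \ref{onto}
and (B), its source is generated by loops freely homotopic to small loops around
the divisors $D_k$. These are contractible in $\Xcal$, so $\Xcal$ is simply
connected. A torsion line bundle is associated with a torsor under a finite group
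$\mu_m$, and every such torsor is trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{div}]
The coefficients are integers, because $b$ is even and $b-10$ is divisible by $4$
when $\epsilon=2$. By Lemma \ref{free} it suffices to prove the relations over
$\Q$. Put $\xi=\eta/\epsilon$.

Let $R\subset\Ccal$ be the zero divisor of $df$, viewed as a section of
$\omega_\pi\otimes f^*\omega_q^{-1}$, and let $S=f_*R\subset\Pcal$ be the branch
divisor. The latter is cut out by the determinant of the trace form on
$f_*\Ocal_\Ccal$. Thus their classes are
\[
R=\omega_\pi-f^*\omega_q,\qquad
S=-2\det f_*\Ocal_\Ccal=2q^*\xi-\frac b2\,\omega_q .
\]
The local models show that $\Ccal$ is smooth. Mumford's formula, applied to $\pi$
and to $q$, gives $\pi_*(\omega_\pi^2)=12\lambda-D_1$ and $q_*(\omega_q^2)=0$. It
follows that $\pi_*\big((f^*\omega_q)^2\big)=0$ and
\[
\pi_*(\omega_\pi\cdot f^*\omega_q)=\pi_*(R\cdot f^*\omega_q)
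=q_*(S\cdot\omega_q)=-4\xi .
\]

Both $S$ and $R$ are finite and flat over $\Xcal$. In the three models the
discriminant of $S$ over $\Xcal$ is, up to a unit, $a$, $a^2$ and $a^3$. The
divisor $R$ is given by $z=0$, $(x-c)^2=a$ in the first model, is \'etale over the
base in the second, and is given by $3z^2+a=0$ in the third. So its discriminant
is $a$, $1$ and $a$. Computing the classes of the two discriminants by adjunction,
we obtain
\begin{align*}
D_1+2D_2+3D_3&=q_*\big(S\cdot(S+\omega_q)\big)=2(b-2)\xi+2b\xi=4(b-1)\xi,\\
D_1+D_3&=\pi_*\big(R\cdot(R+\omega_\pi)\big)=2(12\lambda-D_1)+12\xi .
\end{align*}
The first line is \eqref{relM}. The second gives $D_3=24\lambda+12\xi-3D_1$, which
is \eqref{rel3}. Substituting this into the first line, we find
$D_2=(2b-20)\xi-36\lambda+4D_1$, which is \eqref{rel4}.
\end{proof}

\end{document}
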